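# An exact contragredient for holonomic locally analytic representations

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $G$ be an open subgroup of a connected reductive $p$-adic group. Schneider and Teitelbaum [ST3] asked for a contragredient of admissible locally analytic $G$-representations, and supplied a substitute on a derived category. Their functor places smooth representations and principal series in different degrees. It does not respect irreducibility either: for $SL_2(\mathbb Q_p)$ it exchanges an irreducible principal series with the one containing the constants.

We show that an exact, involutive contragredient extending the smooth one does exist for representations of Banach origin. Let $\Pi$ be an admissible Banach space representation whose locally analytic vectors $\Pi^{an}$ have a regular infinitesimal character. Under a tameness condition on $G$, every subquotient of $\Pi^{an}$ has such a contragredient. The condition holds for $GL_n(F)$ with $F/\mathbb Q_p$ tamely ramified, and for all reductive groups of given absolute rank once $p$ is large. The result applies in particular to the Hecke eigenspaces in completed cohomology treated in [DPS1], when their infinitesimal character is regular.

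There are two steps. The first is to multiply the dualizing module of [ST3] by the smallest nonzero ideal in a central quotient of the enveloping algebra. This gives an exact duality on the *holonomic* representations, those whose localization on the flag variety has minimal dimension. The second and main step is to prove that $\Pi^{an}$ is holonomic. At suitable radii the symbol of a logarithm is an Artin-Schreier polynomial, whereas the support of an Iwasawa module is a cone. Together these facts attach a rational curve in the nilpotent cone to each point of the support. Such curves form an isotropic family, and Lang's theorem turns this into the required estimate on the cotangent bundle of the flag variety.

The first step rests on the localization theorem and Bernstein inequality of Ardakov and Wadsley [AW1]. Duality for weakly holonomic modules on rigid spaces is due to [ABW], and equivariantly to Schmidt and Vu [SV]. Combined with [Ard], the latter already gives an exact duality for the trivial infinitesimal character. Here we treat all regular characters, give a formula within representation theory, and compare it with the smooth contragredient. For related dualities on Lie algebra modules see [GY].

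The closest predecessors of the second step are the dimension estimates of [DPS2], Sorgdrager's sharp bound for forms of $GL_2$ [Sor], and Ding's finite length theorem for those groups [Din]. We take from [Sor] the use of weighted norms and of Frobenius twists in the symbols of central elements. The isotropy argument adapts Ginzburg's proof [Gin] that the global nilpotent cone is Lagrangian. A bound for the dimension of $\Pi$ would not suffice here, because the moment map has fibres of positive dimension.

We do not construct a contragredient for singular infinitesimal characters or for non-holonomic representations. The second step is not proved for wildly ramified groups or, outside type $GL_n$, at primes which are not very good.

Section 1 states the results. Sections 2 to 4 construct the duality over enveloping algebras, their completions, and distribution algebras. Section 5 contains the geometric estimate, and Section 6 applies it to Banach space representations.

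## 1. The problem

Let $K/\mathbb Q_p$ be finite, with integers $o$, uniformizer $\pi$, residue field $k$, and valuation normalized by $v(p)=1$. Let $\mathbf G$ be a connected reductive $\mathbb Q_p$-group, not a torus, which splits over $K$. Groups over extensions of $\mathbb Q_p$ are included by Weil restriction. Let $\mathfrak g$ be its Lie algebra and $G\subseteq\mathbf G(\mathbb Q_p)$ an open subgroup. We write $X$ for the flag variety of $\mathbf G_K$, $N$ for its dimension, and $\ell$ for the rank of $\mathbf G_K$.

The strong dual $V\mapsto V'$ is an anti-equivalence from admissible locally analytic representations to coadmissible $D(G,K)$-modules ([ST2] §6). Fix a character $\chi$ of the centre of $U(\mathfrak g_K)$ whose Harish-Chandra parameter is regular and defined over $K$. Its kernel is central in $D(G,K)$. Let
$$U,\qquad D(G),\qquad \mathscr D(G)$$
be the quotients by $\ker\chi$ of $U(\mathfrak g_K)$, of $D(G,K)$, and of the bimodule $\mathscr D_K(G)=C_c^{an}(G,K)'$ of [ST3] §2. For compact open $H\subseteq G$ we have $\mathscr D(G)=\prod_{g\in G/H}\delta_gD(H)$. Let $\mathcal C_\chi$ be the category of coadmissible $D(G)$-modules. Inversion on $G$ turns right $D(G)$-modules into left modules for the dual character $\chi^*$.

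A two-sided ideal $I\subseteq U$ is $\mathrm{Ad}(G)$-stable and finitely generated on both sides. Hence $D(H)I$ and $ID(H)$ are closed ([ST2] §3), and both equal the closure of $K[H]I$. Thus
$$\mathscr D(G)I=I\mathscr D(G)=\prod_{g\in G/H}\delta_gD(H)I$$
is a bimodule. The ring $U$ has a smallest nonzero two-sided ideal $J$ (Lemma 2.1). We call $M\in\mathcal C_\chi$, and the representation dual to it, *holonomic* if
$$\mathrm{Ext}^i_{D(G)}(M,\mathscr D(G)J)=0\qquad\text{for }i<N .$$
Let $\mathcal H_\chi$ be the full subcategory of these modules, and put
$$\widetilde M:=\mathrm{Ext}^N_{D(G)}(M,\mathscr D(G)J).$$

**Theorem 1.1:** *i. The subcategory $\mathcal H_\chi\subseteq\mathcal C_\chi$ is closed under subobjects, quotients and extensions. The functor $M\mapsto\widetilde M$ is an exact anti-equivalence $\mathcal H_\chi\to\mathcal H_{\chi^*}$, and naturally $\widetilde{\widetilde M}\cong M$.*

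*ii. Let $\sigma$ be an admissible smooth representation with smooth contragredient $\widetilde\sigma$, and $W$ an irreducible algebraic representation with infinitesimal character $\chi$. Then $M=(\sigma\otimes W^*)'$ is holonomic, and naturally $\widetilde M\cong(\widetilde\sigma\otimes W)'$.*

*iii. A module in $\mathcal C_\chi$ is holonomic if it is topologically generated by vectors which are finite under a Borel subalgebra of $\mathfrak g_K$.*

For holonomic $V$ we define the contragredient $\widetilde V$ by $(\widetilde V)'=\widetilde{V'}$. It reverses the lattice of closed subrepresentations, so it preserves topological irreducibility and length. Part iii covers principal series and the representations of [OS]. The main result requires the following condition.

**(TAME)** There are a finite tamely ramified Galois extension $L/\mathbb Q_p$ and a Galois-stable split reductive $o_L$-model $\mathcal G$ of $\mathbf G_L$. Moreover, either $p$ is very good for $\mathbf G$, or $\mathbf G_L$ is a product of general linear groups.

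This holds for $\mathrm{Res}_{F/\mathbb Q_p}\mathbf H$ if $F$ is tame and $\mathbf H$ is either $GL_n$ or an unramified group for which $p$ is very good. By Bruhat-Tits theory it holds for every $\mathbf G$ if $p$ is large in terms of $\ell$.

**Theorem 1.2:** *Assume (TAME). Let $\Pi$ be an admissible Banach space representation of $G$ with $(\Pi^{an})'\in\mathcal C_\chi$. Then $\Pi^{an}$ and all its subquotients are holonomic.*

No unitarity is assumed, and $G$ may be compact.

## 2. The dualizing ideal

We index the sheaves $\mathcal D_\mu$ of twisted differential operators on $X$ by Harish-Chandra parameters. Thus $\mathcal D_\rho=\mathcal D_X$, $\mathcal D_\mu^{op}=\mathcal D_{-\mu}$, and $\mathcal O(\nu)\otimes\mathcal D_\mu\otimes\mathcal O(-\nu)=\mathcal D_{\mu+\nu}$, with $\mathcal O(2\rho)$ ample. If $\mu$ is a parameter of $\chi$ then $R\Gamma(X,\mathcal D_\mu)=U$. If $\mu$ is also dominant, then quasi-coherent $\mathcal D_\mu$-modules are acyclic and $\Gamma$ is an equivalence onto $U$-modules [BB].

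Fix a dominant parameter $\mu$ of $\chi$, and let $w$ be the longest element of its integral Weyl group. Then $-w\mu$ is regular dominant, and $\mu-w\mu$ lies in the root lattice. Put
$$\mathcal D=\mathcal D_\mu,\quad \mathcal D'=\mathcal D_{w\mu},\quad \mathcal L=\mathcal O(\mu-w\mu),\quad \mathcal B=\mathcal D\otimes\mathcal L=\mathcal L\otimes\mathcal D'.$$
The localization theorem applies to left $\mathcal D$-modules and to right $\mathcal D'$-modules. The bimodule $\mathcal B$ is locally free of rank one on each side.

**Lemma 2.1:** *The ring $U$ has a smallest nonzero two-sided ideal $J$, and $J\cong\Gamma(X,\mathcal B)$ as a bimodule.*

Proof: View $\mathcal B$ as a $\mathcal D_\mu\boxtimes\mathcal D_{-w\mu}$-module supported on the diagonal of $X\times X$. It is simple, since Weyl algebras are simple. By localization for $\mathbf G\times\mathbf G$, the bimodule $\Gamma(\mathcal B)$ is simple.

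The fibre of $\mathcal D$ at a point $x$ is a Verma module with dominant parameter. It contains the Verma module obtained by applying $w$ ([Dix] 7.6.23), whose generating line is isomorphic to $\mathcal L_x$ under the stabilizer of $x$. This gives a nonzero invariant section $\beta$ of $\mathcal L^{-1}\otimes\mathcal D$. It commutes with $U$, so $b\mapsto b\beta$ embeds $\Gamma(\mathcal B)$ in $U$ as a minimal ideal $J$. Since $U$ is a domain, any nonzero ideal meets $J$, and hence contains it. ∎

Let $Q$ be a finitely generated $U$-module. Resolving $Q$ by finite free modules and using exactness of $\Gamma$ on right $\mathcal D'$-modules, we get
$$\mathrm{Ext}^i_U(Q,J)=\Gamma\bigl(X,\mathcal Ext^i_{\mathcal D}(\mathcal D\otimes_UQ,\mathcal B)\bigr).\tag{1}$$
In particular these groups vanish for $i\ne N$ if the localization of $Q$ is a holonomic $\mathcal D$-module. We then call $Q$ holonomic.

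**Lemma 2.2:** *Let $W$ be as in Theorem 1.1.ii, and write $\mathrm{End}(W)=U/I$. There is an $\mathrm{Ad}(\mathbf G)$-equivariant exact sequence of finitely generated left $U$-modules*
$$0\to J\to Y_N\to\dots\to Y_1\to U/I\to0$$
*whose connecting map $\mathrm{Hom}_U(W,U/I)\to\mathrm{Ext}^N_U(W,J)$ is bijective.*

Proof: The localization of $W$ is a line bundle, and so is its $\mathcal Ext^N$. By (1), $\mathrm{Ext}^N_U(W,J)$ is a finite dimensional simple right $U$-module, hence is $W^*$. Therefore $\mathrm{Ext}^N_U(U/I,J)\cong U/I$ as a bimodule.

Compute this group from an equivariant resolution of $U/I$ by modules $U\otimes W_i$, where the $W_i$ are algebraic representations of the adjoint group. That group preserves the line of central elements in $U/I$, and fixes it because it has no nontrivial characters. By complete reducibility the class $1$ is represented by an equivariant cocycle. The associated Yoneda extension has the required properties. ∎

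## 3. Holonomic duality - Banach algebras

Fix a split reductive $o$-model of $\mathbf G_K$, with Lie algebra $\mathfrak g_o$ and flag scheme $X_o$. In this section $c\in\pi o$ is nonzero and sufficiently small. Put
$$U_c=\bigl(\widehat{U(c\mathfrak g_o)}\otimes_oK\bigr)/(\ker\chi),\qquad J_c=U_cJ=JU_c ,$$
where the hat denotes $\pi$-adic completion. The Banach algebra $U_c$ is noetherian and flat over $U$. The maps $U_c\to U_{c'}$ for $|c|\le|c'|$ are flat on both sides ([AW2] §6).

Let $\mathcal D^\circ_c$ be the sheaf of rings on $X_o$ generated inside $\mathcal D$ by $\mathcal O_{X_o}$ and $c\mathfrak g_o$, and put $\mathcal D_c=\widehat{\mathcal D^\circ_c}\otimes K$. Define $\mathcal D'_c$ likewise, and put $\mathcal B_c=\mathcal D_c\otimes\mathcal L=\mathcal L\otimes\mathcal D'_c$. The reduction $\mathcal D_c^\circ/\pi$ is the sheaf of functions on $T^*X_k$. The map from $U(c\mathfrak g_o)/\pi=S(\mathfrak g_k)$ to it is given by the moment map $\Phi:T^*X_k\to\mathfrak g_k^*$.

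On a Weyl translate of the big cell, $\mathcal D_c$ is the Tate-Weyl algebra $R=K\langle x_1,\dots,x_N,c\partial_1,\dots,c\partial_N\rangle$. We use the following facts from [AW1], Theorem 3.3 and Theorem B. The ring $R$ is Auslander regular. A finitely generated nonzero $R$-module has grade $2N-d$, where $d$ is the dimension of the reduction of a finitely generated lattice. Finally, $d\ge N$.

The first part of the next statement is [AW1] Theorem C, extended to all $p$ in [Ard] §5.3. We include a short proof.

**Proposition 3.1:** *i. The functor $\Gamma$ is an equivalence from coherent left $\mathcal D_c$-modules, resp. coherent right $\mathcal D'_c$-modules, onto finitely generated left, resp. right, $U_c$-modules.*

*ii. $\Gamma(\mathcal B_c)\cong J_c$ as a bimodule.*

Proof: i. Filtering by order and using that the moment map is projective, we see that the $H^i(X_o,\mathcal D_c^\circ)$ are finitely generated over $U(c\mathfrak g_o)$. Their $\pi$-torsion is therefore bounded, so cohomology commutes with completion of the Čech complex. Hence $R\Gamma(\mathcal D_c)=U_c$.

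A coherent module $\mathcal Q$ has a coherent lattice, whose reduction is a coherent sheaf on the closed subscheme $T^*X_k$ of $X_k\times\mathfrak g_k^*$. For large $a$ the twist of this reduction by $\mathcal O(2a\rho)$ is acyclic and globally generated. Lifting sections shows that $\mathcal Q$ is a quotient of a finite sum of copies of $\mathcal D_c\otimes\mathcal O(-2a\rho)$. By [BB], the latter is a quotient of a finite free module. So $\mathcal Q$ has a left resolution by finite free modules.

As cohomological dimension is finite, $\mathcal Q$ is acyclic. Thus $\mathcal D_c$ is a projective generator, which gives the equivalence. The same argument applies to $-w\mu$.

ii. We have $\mathcal B_c=\mathcal D_c\otimes_UJ$. So $\Gamma(\mathcal B_c)=U_c\otimes_UJ=J_c$. This identification is right $U$-linear and continuous, hence right $U_c$-linear. ∎

Call a finitely generated left or right $U_c$-module $Q$ holonomic if $\mathrm{Ext}^i_{U_c}(Q,J_c)=0$ for $i<N$.

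**Proposition 3.2:** *Let $Q$ be a finitely generated $U_c$-module.*

*i. $\mathrm{Ext}^i(Q,J_c)$ is zero for $i>N$ and holonomic for $i=N$. Holonomic modules form a Serre subcategory.*

*ii. The morphism $Q\to R\mathrm{Hom}(R\mathrm{Hom}(Q,J_c),J_c)$ is an isomorphism.*

*iii. Let $Q^\circ\subseteq Q$ be a finitely generated $\widehat{U(c\mathfrak g_o)}$-lattice, and $S\subseteq\mathfrak g_k^*$ the support of $Q^\circ/\pi$. If $\dim\Phi^{-1}(S)\le N$ then $Q$ is holonomic.*

*iv. Base change along $U\to U_c$ and $U_c\to U_{c'}$ preserves holonomicity.*

Proof: By Proposition 3.1, formula (1) remains true with subscripts $c$.

i. By (1) the assertions are local, so they concern $\mathrm{Ext}^i_R(\cdot,R)$. This module has grade at least $i$ by the Auslander condition, whereas nonzero modules have grade at most $N$. Over an Auslander regular ring the modules of grade at least $N$ form a Serre subcategory.

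ii. By i. both functors have bounded amplitude, so it suffices to treat $Q=U_c$. Here (1), for right modules, gives $R\mathrm{Hom}(J_c,J_c)=\Gamma(\mathcal End_{\mathcal D'_c}\mathcal B_c)=U_c$.

iii. The image of $\widehat{\mathcal D_c^\circ}\otimes Q^\circ$ is a lattice in the localization of $Q$. Its reduction is a quotient of $\Phi^*(Q^\circ/\pi)$, so has dimension at most $N$. Hence the local grade is at least $N$.

iv. By flatness, $\mathrm{Ext}^i_{U_{c'}}(U_{c'}\otimes Q,J_{c'})=\mathrm{Ext}^i_{U_c}(Q,J_c)\otimes U_{c'}$. The same holds for $U\to U_c$. ∎

## 4. Holonomic duality - coadmissible modules

Choose a uniform open subgroup $H\subseteq G$ with $\log H\subseteq p^2\mathfrak g_o$. For large $n$ the exponential series maps $H^{p^n}$ into $U_{p^n}^\times$. Let $A_n$ be the quotient of $U_{p^n}\rtimes H$ which identifies each element of $H^{p^n}$ with its image. Then
$$A_n=\bigoplus_{h\in H/H^{p^n}}\delta_hU_{p^n},\qquad D(H)=\varprojlim A_n ,$$
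and this is a two-sided Fréchet-Stein presentation ([Ard] §§6.2, 6.5). For $M\in\mathcal C_\chi$ put $M_n=A_n\otimes_{D(H)}M$. This is a finitely generated $U_{p^n}$-module, and it depends exactly on $M$.

For a finitely generated $U$-module $Y$, the module $D(H)\otimes_UY$ is finitely presented, so equals $\varprojlim A_n\otimes_UY$. It follows that $D(H)$ and $\mathscr D(G)$ are flat over $U$. The same argument applies before dividing by $\ker\chi$.

**Lemma 4.1:** *Let $T$ be a two-sided ideal or a quotient ring of $U$, and $M\in\mathcal C_\chi$. Then $E^i=\mathrm{Ext}^i_{D(G)}(M,\mathscr D(G)\otimes_UT)$ is a coadmissible right module, and*
$$E^i\otimes_{D(H)}A_n\cong\mathrm{Ext}^i_{A_n}(M_n,A_n\otimes_UT)\cong\mathrm{Ext}^i_{U_{p^n}}(M_n,U_{p^n}\otimes_UT).$$

Proof: Projection to the identity coset exhibits $\mathscr D(G)\otimes T$ as coinduced from $D(H)\otimes T$, as in [ST3] Lemma 2.2. Similarly $A_n\otimes T$ is coinduced from $U_{p^n}\otimes T$. Both ring extensions are free. Shapiro's lemma therefore gives the second isomorphism and reduces the rest to $G=H$.

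By flatness, $\mathrm{Ext}^i_{D(H)}(M,A_n\otimes T)=\mathrm{Ext}^i_{A_n}(M_n,A_n\otimes T)$. Since $A_n\otimes_UT=T\otimes_UA_n$, these finitely generated right $A_n$-modules are compatible with base change as $n$ varies. Their $\varprojlim^1$ vanishes ([ST2] §3). Now apply $\mathrm{Ext}^*_{D(H)}(M,\cdot)$ to the exact sequence
$$0\to D(H)\otimes T\to\prod_nA_n\otimes T\to\prod_nA_n\otimes T\to0 .\qquad∎$$

Thus $M$ is holonomic if and only if the $U_{p^n}$-module $M_n$ is holonomic for all large $n$.

Proof of Theorem 1.1: i. Lemma 4.1 and Proposition 3.2.i show that $\mathcal H_\chi$ is a Serre subcategory, that $\widetilde M$ is holonomic, and that the other Ext-groups vanish on $\mathcal H_\chi$. In particular $M\mapsto\widetilde M$ is exact.

The isomorphism $\widetilde M\cong R\mathrm{Hom}(M,\mathscr D(G)J)[N]$ is adjoint to a pairing
$$M\otimes_K\widetilde M\longrightarrow\mathscr D(G)J[N]$$
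in the derived category of bimodules. Its other adjoint is a natural map $M\to\widetilde{\widetilde M}$. Project the pairing to $D(H)J$, extend scalars to $A_n$ on both sides, and project to $J_{p^n}$. We obtain a pairing $M_n\otimes_K\widetilde M_n\to J_{p^n}[N]$. Under Lemma 4.1 its two adjoints are the base changes of the original ones. The first is an isomorphism, hence so is the second, by Proposition 3.2.ii. So $M\to\widetilde{\widetilde M}$ is bijective at each level, and therefore bijective.

ii. We have $M=\sigma^*\otimes W$. For large $n$ the module $M_n$ is a finite sum of copies of $W$, so $M$ is holonomic.

Apply $\mathscr D(G)\otimes_U\cdot$ to the sequence of Lemma 2.2. The result is an exact sequence of left $D(G)$-modules, with the commuting right $G$-action $(\lambda\otimes y)g=\lambda\delta_g\otimes g^{-1}y$. Hence its connecting map
$$\mathrm{Hom}_{D(G)}(M,\mathscr D(G)/\mathscr D(G)I)\longrightarrow\widetilde M$$
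is $G$-equivariant. By Lemmas 4.1 and 2.2 it is the projective limit of bijections between finite dimensional spaces, so it is a topological isomorphism.

A locally analytic function orthogonal to $\mathscr D(G)I$ is locally a matrix coefficient of $W$. Thus $\mathscr D(G)/\mathscr D(G)I=\mathscr D_K^\infty(G)\otimes W\otimes W^*$ with the diagonal actions, where $\mathscr D_K^\infty(G)=C_c^\infty(G,K)^*$. As $\mathrm{End}_{\mathfrak g}(W)=K$, the source of the connecting map is
$$\mathrm{Hom}_{D^\infty(G,K)}(\sigma^*,\mathscr D_K^\infty(G))\otimes W^* .$$
Since $G$ is unimodular, [ST3] Lemma 1.4 identifies this with $\widetilde\sigma^*\otimes W^*$.

iii. If $x$ is finite under a Borel subalgebra, so is $\delta_gx$. The localization of $U\delta_gx$ then has characteristic variety in the union of the conormal bundles to the corresponding Schubert cells, so is holonomic. The images of these modules span a dense subspace of $M_n$, hence finitely many of them generate $M_n$ over $U_{p^n}$. Apply Proposition 3.2.i and iv. ∎

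## 5. Curves in the nilpotent cone

In this section we work over $\bar k$. Let $\mathsf G$ be a connected reductive group for which $p$ is very good, or a product of general linear groups. Let $\mathsf g$ be its Lie algebra and $\mathsf X$ its flag variety, of dimension $N$. Let $\mathcal N$ be the image of
$$\Phi:T^*\mathsf X=\{(\xi,\mathsf b):\xi(\mathsf b)=0\}\longrightarrow\mathsf g^* .$$
An invariant form identifies $\mathcal N$ with the nilpotent cone. We use the following facts ([Jan] §§2, 5).

(a) There are finitely many orbits in $\mathcal N$. They are stable under nonzero scalars, and their orbit maps are smooth.

(b) The centralizer of a nilpotent element lies in a parabolic subgroup $\mathsf P$ whose nilradical contains the element.

By (a) and (b) each orbit maps equivariantly to some $\mathsf G/\mathsf P$, over which $\mathsf X$ is Zariski locally trivial. Hence $T^*\mathsf X(\Omega)\to\mathcal N(\Omega)$ is surjective for every field $\Omega\supseteq\bar k$.

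By (a), each orbit carries the Kirillov symplectic form. Contraction with the Euler field gives, with suitable signs, a primitive $\alpha$ of this form with $\alpha(y\cdot\xi)=\xi(y)$ for $y\in\mathsf g$. Let $Y$ be a smooth irreducible variety and $\xi:Y\to\mathcal N$ a morphism. We write $\alpha(\xi)$ for the rational one-form on $Y$ pulled back from the orbit which contains the generic value of $\xi$.

**Lemma 5.1:** *For every rational lift $(\xi,b):Y\dashrightarrow T^*\mathsf X$, the pullback of the Liouville form is $\alpha(\xi)$.*

Proof: The pullback takes the value $\xi(y)$ on a tangent vector $\tau$ whenever $db(\tau)=y\cdot b$. Let $b'$ be a second lift. After shrinking $Y$, the pair $(b,b')$ maps into a single $\mathsf G$-orbit in $\mathsf X\times\mathsf X$. Its orbit map is smooth, because the intersection of two Borel subgroups is smooth. So one element $y$ induces both $db(\tau)$ and $db'(\tau)$, and the two pullbacks agree.

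Étale locally we may write $\xi=g\cdot\xi_0$ with $g:Y\to\mathsf G$ and $\xi_0$ constant, and use the lift $g\cdot(\xi_0,\mathsf b_0)$. For this lift both forms equal $\xi(dg\,g^{-1})$. ∎

Let $e$ be prime to $p$, let $\zeta$ be a primitive $e$-th root of unity, and let $\theta$ be an automorphism of $\mathsf G$ with $\theta^e=1$. Let $\mathsf g_i^*$, for $i$ modulo $e$, be its $\zeta^i$-eigenspace, and put $\mathsf G_0=(\mathsf G^\theta)^\circ$.

The intersection of a nilpotent orbit with $\mathsf g_0^*$ is its $\theta$-fixed locus. This locus is smooth and symplectic, with tangent space $\mathsf g^\theta\cdot\xi$ at $\xi$. Hence $\mathcal N\cap\mathsf g_0^*$ consists of finitely many $\mathsf G_0$-orbits, and $d\alpha$ is nondegenerate on each.

**Lemma 5.2:** *Let $\xi_i:Y\to\mathsf g_i^*$, for $0\le i\le e$, be morphisms such that $\xi(z)=\sum_iz^i\xi_i$ takes values in $\mathcal N$ for all $z\in\bar k$. Then*
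$$\alpha(\xi(1))=\alpha(\xi_0)+\alpha(\xi_e).$$

Proof: Put $\xi(t,z)=\sum_it^{e-i}z^i\xi_i$. This takes values in $\mathcal N$, which is a closed cone. Choose a Borel subalgebra over $\bar k(Y)(z)$ annihilated by $\xi(1,z)$. Since $\mathsf X$ is proper, it extends, after shrinking $Y$, to a morphism $b:Y\times\mathbb P^1\to\mathsf X$. We get a morphism
$$(\xi,b):Y\times(\mathbb A^2\setminus0)\longrightarrow T^*\mathsf X .$$
Pull back the Liouville form and take its component along $Y$. This is regular on $\mathbb A^2\setminus0$ and homogeneous of degree $e$. It therefore equals $\sum_it^{e-i}z^i\eta_i$ for one-forms $\eta_i$ on $Y$.

By Lemma 5.1 its value at any given $(t,z)$ is $\alpha(\xi(t,z))$. But $\xi(t,\zeta z)=\theta\xi(t,z)$, and $\theta$ preserves $\alpha$. So $\eta_i=0$ for $0<i<e$. Now evaluate at $(1,0)$, $(0,1)$ and $(1,1)$. ∎

Let $\varphi$ be the Frobenius map for an $\mathbb F_p$-structure on $\mathsf G$, and suppose that it preserves $\mathsf G_0$ and $\mathsf g_0^*$. For $u=u_0+\dots+u_{e-1}\in\mathsf g^*$, with $u_i\in\mathsf g_i^*$, put
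$$\xi_u(z)=u_0+zu_1+\dots+z^{e-1}u_{e-1}-z^e\varphi(u_0).$$

**Proposition 5.3:** *The variety*
$$Z=\{(u,\mathsf b)\in\mathsf g^*\times\mathsf X:\ \xi_u(z)\in\mathcal N\text{ for all }z,\ \ \xi_u(1)(\mathsf b)=0\}$$
*has dimension at most $N$.*

Proof: It suffices to treat the part $Z_O$ where $u_0$ lies in a given $\mathsf G_0$-orbit $O\subseteq\mathcal N\cap\mathsf g_0^*$. Put $O'=-\varphi(O)$. Let $\Xi$ be the variety of tuples $(\xi_0,\dots,\xi_e,\mathsf b)$ with $\xi_i\in\mathsf g_i^*$ such that
$$\xi_0\in O,\qquad \xi_e\in O',\qquad \xi(z)\in\mathcal N\text{ for all }z,\qquad \xi(1)(\mathsf b)=0 .$$
The coefficients $\xi_1,\dots,\xi_{e-1}$ are eigencomponents of $\xi(1)$. Hence $(\xi_0,(\xi(1),\mathsf b),\xi_e)$ defines a closed immersion
$$\Xi\hookrightarrow O\times T^*\mathsf X\times O' .$$
Give the target the product symplectic form, with the sign reversed on the outer factors. By Lemmas 5.1 and 5.2 this form vanishes on the smooth locus of each reduced component of $\Xi$. Therefore $\dim\Xi\le N+\dim O$.

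Consider the map $\mathsf G_0\times Z_O\to\Xi$ given by $(g,u,\mathsf b)\mapsto g\cdot(\xi_u,\mathsf b)$. A point in the fibre over $(\xi,\mathsf b')$ is determined by $g$, which must satisfy
$$g\varphi(g)^{-1}\cdot(-\varphi\xi_0)=\xi_e .$$
So $g\varphi(g)^{-1}$ lies in one coset of a stabilizer. The Lang map has finite fibres, so our fibre has dimension at most $\dim\mathsf G_0-\dim O$. Hence $\dim Z_O\le\dim\Xi-\dim O\le N$. ∎

## 6. Banach space representations

We now assume (TAME). After enlarging $L$, we have $L=L_0(\varpi)$ with $\varpi^e=-p$, where $e$ is prime to $p$ and divisible by $p-1$, and $L_0$ is unramified and contains the $e$-th roots of unity. By Lemma 2.1 the ideal $J$ commutes with finite extension of $K$, and holonomicity is unaffected by such an extension. So we may assume $L\subseteq K$. We use the model $\mathcal G_o$ in Section 3 and the group $\mathsf G=\mathcal G_{\bar k}$ in Section 5.

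Put $\mathfrak l_i=\{x\in\mathfrak g:\varpi^{-i}x\in\mathrm{Lie}\,\mathcal G\}$, so that $\mathfrak l_0\supseteq\dots\supseteq\mathfrak l_e=p\mathfrak l_0$. Decomposition under inertia and unramified descent give
$$\mathrm{Lie}\,\mathcal G=\bigoplus_{i=0}^{e-1}\varpi^{-i}\mathfrak l_i\otimes o_{L_0}.$$
Choose a basis $x_1,\dots,x_d$ of $\mathfrak l_0$ adapted to this chain. There are then integers $0\le a_j<e$ such that the $y_j=\varpi^{-a_j}x_j$ form a basis of $\mathrm{Lie}\,\mathcal G$.

We use the $y_j$ as coordinates on $\mathsf g^*$. A generator of inertia induces an automorphism $\theta$ of $\mathsf G$, for which $\mathsf g_i^*$ is the coordinate subspace belonging to the $j$ with $a_j=i$. The model $\mathcal G$ and the $y_j$ descend to $\mathbb Z_p[\varpi]$. This gives an $\mathbb F_p$-structure on $\mathsf G$ whose Frobenius $\varphi$ raises the coordinates to the $p$-th power. It preserves $\mathsf G_0$ because inertia is normal in the Galois group.

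For a large integer $\kappa$, the group $H=\exp(p^\kappa\mathfrak l_0)$ is a uniform open subgroup of $G$ as in Section 4. Put
$$h_j=\exp(p^\kappa x_j),\qquad b_j=h_j-1,\qquad s=\frac e{p-1},\qquad w_j=s+a_j .$$
Note that $s\le w_j<s+e=ps$. If $\kappa$ is large enough, the Campbell-Hausdorff formula shows that $\omega(h_j)=2w_j/s$ defines a $p$-valuation on $H$ with ordered basis $(h_j)$. Give the ordered monomial $b^\gamma$ the weight $w\gamma=\sum_jw_j\gamma_j$, and put
$$v_m\Bigl(\sum_\gamma d_\gamma b^\gamma\Bigr)=\min_\gamma\Bigl(v(d_\gamma)+\frac{w\gamma}{ep^m}\Bigr).$$
These valuations correspond to norms $\|\cdot\|_r$ of [ST2] §4 with $r\to1$. They are submultiplicative and define the topology of $D(H,K)$. Let $D_m$ be the completion for $v_m$. Put $\Lambda=o[[H]]$, and filter $\Lambda/\pi$ by weight.

Comparisons like the following one occur in [AW1] §10, [DPS2] and [Sor].

**Lemma 6.1:** *i. We have $\mathrm{gr}(\Lambda/\pi)=k[t_1,\dots,t_d]$ and, for large $m$, $\mathrm{gr}\,D_m=(\mathrm{gr}\,K)[t_1,\dots,t_d]$, where $t_j$ is the symbol of $b_j$.*

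*ii. Let $P$ be a finitely generated $\pi$-torsion free $\Lambda$-module, with a good filtration on $P/\pi$. For large $m$, the module $P_m=D_m\otimes_\Lambda P$ has a good filtration with $\mathrm{gr}\,P_m=\mathrm{gr}\,K\otimes_k\mathrm{gr}(P/\pi)$.*

Proof: We use the following observation. Suppose that the reduction of $f\in\Lambda$ has weight at least $a$, and that $a/(ep^m)<v(\pi)$. Then $v_m(f)\ge a/(ep^m)$, and the component of $f$ in this degree is the weight $a$ component of its reduction.

i. The group commutator of $h_i$ and $h_j$ is $g^{p^\kappa}$ for some $g\in H$, and $g^{p^\kappa}-1\equiv(g-1)^{p^\kappa}$ modulo $p$. Thus
$$v_m(b_ib_j-b_jb_i)\ge\min\bigl(1,\,p^\kappa s/(ep^m)\bigr).$$
For large $m$ this exceeds $v_m(b_i)+v_m(b_j)$. That proves the assertion for $D_m$, and the observation gives it for $\Lambda/\pi$.

ii. Choose a sequence $\bar P_2\to\bar P_1\to\bar P_0\to P/\pi\to0$ with finite filtered free $\bar P_i$ and exact associated graded sequence. As $P$ is $\pi$-torsion free, it lifts to an exact sequence over $\Lambda$ ending in $P$. Extend scalars to $D_m$, and divide the degrees of the basis vectors by $ep^m$.

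By the observation, for large $m$ the two differentials are filtered, and their graded maps are the original ones tensored with $\mathrm{gr}\,K$. The graded complex is therefore exact in degree one. Since the filtrations are complete, the differential from degree one to degree zero is strict. The quotient filtration on its cokernel $P_m$ has the stated graded module. ∎

Let $C$ be the support of $\bar k\otimes\mathrm{gr}(P/\pi)$. We view it as a subset of $\mathsf g^*$ by matching $t_j$ with $y_j$. Put $c_m=p^{m+\kappa}\varpi^{-s}$.

**Lemma 6.2:** *For large $m$, the module $P_m$ has a finitely generated $\widehat{U(c_m\mathfrak g_o)}$-lattice whose reduction has support*
$$S_m=\{\xi_u(1):u\in\varphi^m(C)\}.$$

Proof: We have $c_my_j=\varpi^{-w_j}p^m\log(1+b_j)$. In $p^m\log(1+b_j)$ the smallest valuation occurs among the terms of degree $p^{m+i}$, and such a term has valuation $p^iw_j/e-i$. Now
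$$\frac1{p-1}\le\frac{w_j}e<\frac p{p-1},$$
with equality exactly when $a_j=0$. So the minimum is attained only at $i=0$ if $a_j>0$, and exactly at $i=0,1$ if $a_j=0$. In particular $v_m(c_my_j)=0$, and $\widehat{U(c_m\mathfrak g_o)}$ acts on $P_m^\circ=\mathrm{Fil}^0P_m$.

Choose a $k$-algebra homomorphism $\mathrm{gr}\,K\to\bar k$ sending the symbol of $\varpi$ to $1$, and hence that of $p$ to $-1$. The symbol of $c_my_j$ then specializes to
$$t_j^{p^m}\quad\text{if }a_j>0,\qquad\qquad t_j^{p^m}-t_j^{p^{m+1}}\quad\text{if }a_j=0 .$$
These polynomials define the finite morphism $u\mapsto\xi_{\varphi^mu}(1)$.

The filtration induced on $P_m^\circ/\pi$ is finite, with graded module $\bigoplus_{0\le a<v(\pi)}\mathrm{gr}^aP_m$. After extension to $\bar k$ this is isomorphic, over $S(\mathfrak g_k)$, to
$$\bar k\otimes_{\mathrm{gr}\,K}\mathrm{gr}\,P_m=\bar k\otimes_k\mathrm{gr}(P/\pi),$$
with the action given by the above polynomials. Hence $P_m^\circ/\pi$ is finitely generated with support $S_m$. By completeness $P_m^\circ$ is finitely generated. ∎

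Proof of Theorem 1.2: Let $P$ be a finitely generated $\Lambda$-lattice in $\Pi'$. By [ST2] Theorem 7.1,
$$M:=(\Pi^{an})'=D(H,K)\otimes_\Lambda P .$$
So $\ker\chi$ kills $P_m$. By Lemma 6.2, $P_m$ is a finitely generated $U_{c_m}$-module.

*Step 1: $S_m\subseteq\mathcal N$ for large $m$.* Under our hypothesis on $p$, the cone $\mathcal N$ is cut out by the reductions of finitely many homogeneous invariants $f\in S(\mathfrak g_o)$ of positive degree ([Dem], [Jan] §7). Choose a central element $z_f\in U(\mathfrak g_K)$ with leading term $f$. For large $m$, the element $c_m^{\deg f}z_f$ lies in $U(c_m\mathfrak g_o)$, reduces to $f$, and has $\chi$-value in $\pi o$. Hence $f$ kills $P_m^\circ/\pi$.

*Step 2: $P_m$ is holonomic for large $m$.* The set $C$ is the support of a graded module. So $C$ and $\varphi^m(C)$ are stable under the action $z*u=\sum_iz^{s+i}u_i$ of $\bar k^\times$. Since $ps=s+e$, we have
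$$\xi_{z*u}(1)=z^s\,\xi_u(z).$$
By Step 1, $\xi_u(z)\in\mathcal N$ for all $u\in\varphi^m(C)$ and all $z\ne0$, hence also for $z=0$. Thus $\Phi^{-1}(S_m)$ lies in the image of the variety $Z$ of Proposition 5.3 under $(u,\mathsf b)\mapsto(\xi_u(1),\mathsf b)$. It therefore has dimension at most $N$, and Proposition 3.2.iii applies.

*Step 3: $M$ is holonomic.* Fix a large $n$. For large $m$ the continuous map $D(H,K)\to A_n$ extends to $D_m$, and $M_n=A_n\otimes_{D_m}P_m$. As $A_n$ is spanned over $U_{p^n}$ by $H$, the map
$$U_{p^n}\otimes_{U_{c_m}}P_m\longrightarrow M_n$$
is surjective. By Proposition 3.2.iv and i, $M_n$ is holonomic. So $M$ is holonomic, and by Theorem 1.1.i so are its subquotients. ∎

In general we do not claim that the contragredient of $\Pi^{an}$ again comes from a Banach space representation. For generic $\chi$ it does.

**Corollary 6.3:** *In the situation of Theorem 1.2, suppose that $\langle\mu,a^\vee\rangle\notin\mathbb Z$ for all roots $a$. Put $\Lambda_K=\Lambda\otimes K$. Then $\mathrm{Ext}^i_{\Lambda_K}(\Pi',\Lambda_K)=0$ for $i\neq N+\ell$, and the remaining group is dual to an admissible Banach space representation $\widetilde\Pi$ of $G$. The functor $\Pi\mapsto\widetilde\Pi$ is exact and involutive, and $\widetilde\Pi^{an}$ is the contragredient of $\Pi^{an}$.*

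Proof: Here $w=1$, so $J=U$. The ideal $\ker\chi$ is generated by $\ell$ elements forming a regular sequence on $U(\mathfrak g_K)$. By flatness they also form one on $D(G,K)$ and on $\mathscr D_K(G)$. The Koszul complex gives
$$\mathrm{Ext}^{i+\ell}_{D(G,K)}(M,\mathscr D_K(G))\cong\mathrm{Ext}^i_{D(G)}(M,\mathscr D(G)).$$
By Theorems 1.1 and 1.2 this is $\widetilde M$ for $i=N$ and zero otherwise.

The ring $D(H,K)$ is faithfully flat over $\Lambda_K$ ([ST2] Theorem 5.2). By [ST3] Proposition 2.3, the left hand side is therefore $\mathrm{Ext}^{i+\ell}_{\Lambda_K}(\Pi',\Lambda_K)\otimes_{\Lambda_K}D(H,K)$, and the vanishing follows. The Ext-group over $\Lambda_K$ has a compatible $G$-action, obtained by Shapiro's lemma from $\prod_{g\in G/H}\delta_g\Lambda_K\subseteq\mathscr D_K(G)$. This defines $\widetilde\Pi$ and identifies its locally analytic vectors. Exactness follows from the vanishing, and involutivity from the finite global dimension of $\Lambda_K$. ∎
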